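\documentclass{amsart}
\usepackage{amssymb}

\newtheorem*{teono}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\mc}{\mathcal}
\newcommand{\cc}{\mathbf c}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\NP}{NP}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Iw}{Iw}

\begin{document}

\title[A $p$-adic Weyl law]{A $p$-adic Weyl law for Shimura curves, Hilbert modular forms and unitary groups}
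\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We count the overconvergent eigenforms of fixed $p$-adic weight and slope at most $h$ for Shimura curves, totally definite quaternion algebras, and definite unitary groups of any rank $n$. We assume $p\geq\max(n,3)$ and we localize at a non-Eisenstein maximal ideal. For almost every $p$-adic limit of algebraic weights, we prove that the number of these forms is $\cc h^D+O(h^{D-1/13})$, where $D$ is the dimension of the flag variety and $\cc$ is explicit. This holds for the full eigenvariety when $p$ is unramified, and for the $\mc P$-adic eigenvariety at a prime $\mc P$ of arbitrary ramification. If the ramification index is less than $p-1$, we also determine how the constant varies along discs that reach the boundary of the weight space: it is governed by the equilibrium potential of the set of integral weights.
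\end{abstract}

\maketitle

\section*{Introduction}
Let $p$ be a prime and fix a tame level. For every $p$-adic weight $\kappa$, Coleman showed in \cite{coleman} that the $U$ operator is compact on the overconvergent modular forms of weight $\kappa$. The valuations of its non-zero eigenvalues, the \emph{slopes}, therefore tend to infinity. Let $\mc N_\kappa(h)$ be the number of slopes that are at most $h$. This is the degree, over $\kappa$, of the part of slope at most $h$ of the spectral curve, and it is natural to ask how it grows. In \cite{wan}, Wan proved a quadratic lower bound for the Newton polygon of $U$, which gives $\mc N_\kappa(h)=O(h)$ in integral weight. In \cite{calegari}, Calegari developed an analogy between $U$ and the hyperbolic Laplacian (see also \cite{vonk}, where it is traced back to Blasius). It predicts a \emph{Weyl law}: $\mc N_\kappa(h)$ should be asymptotic to $h$ times a volume.

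For $\GL_2(\Q_p)$ the slopes are known in several situations. We mention the work of Buzzard and Calegari for $p=2$ in \cite{bc}, that of Liu, Wan, and Xiao near the boundary of the weight space in \cite{lwx}, and the cases of the ghost conjecture of \cite{bp} that are proved in \cite{ltxz} and \cite{wang}. Ren and Zhao extended the results of \cite{lwx} to Hilbert modular forms when $p$ is totally split, see \cite{renzhao}.

Eigenvarieties exist for many other groups. Let $F$ be a totally real field and let $\mc P$ be a prime above $p$. Building on \cite{kassaei}, Brasca constructed in \cite{brasca} an eigencurve for Shimura curves over $F$. Its weight space is the Schneider--Teitelbaum variety of locally $F_{\mc P}$-analytic characters. Chenevier treated definite unitary groups in \cite{chenevier}, and Emerton gave a general construction by completed cohomology in \cite{emerton} (see \cite{ding} for Shimura curves). Much less is known about the slopes in these cases. Lower bounds for the Newton polygon are given in \cite{chenevier} and \cite{birkbeck}. The closest work to ours is \cite{ye}. For unitary groups of rank $n$ over $\Q$, Ye proved a lower bound of order $x^{1+2/n(n-1)}$ near the boundary of the weight space. For certain weights she also found points, on a curve of the same order with another constant, that lie above the polygon. She pointed out the obstacle to matching the two bounds, which is also met in \cite{renzhao}: when the flag variety has dimension greater than $1$, the classical forms cannot be expected to be the forms of smallest slope.

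In this work we prove a Weyl law, with its exact constant, in any rank. Let $G$ be the adjoint group of a quaternion algebra over $F$ that splits at no more than one infinite place (so $n=2$), or a definite unitary group of rank $n$ over $F$. Suppose that $p\geq\max(n,3)$. We consider either all the weights, if $p$ is unramified in $F$, and then we set $d=[F:\Q]$, or the locally $F_{\mc P}$-analytic weights at an arbitrary $\mc P$, as in \cite{brasca}, and then we set $d=1$. We work with the completed cohomology $\Pi$ of $G$, localized at a non-Eisenstein maximal ideal; the precise assumptions are in Section~\ref{sec: setting}. Let $U$ be the operator attached to $\diag(\varpi^{a_1},\ldots,\varpi^{a_n})$, where $a_1>\cdots>a_n$ and $\varpi$ is a uniformizer, of valuation $1$. We set
\[
D=d\,\frac{n(n-1)}{2},\qquad \cc=\frac{w}{D!\prod_{i<j}(a_i-a_j)^d},
\]
where $w$ is the dimension of the space of forms of Iwahori level and trivial algebraic weight, averaged over the tame nebentypus. Our main result is the following (Theorem~\ref{teo: weyl}).
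\begin{teono}
For Haar-almost every $\kappa$ in the $p$-adic closure of the set of algebraic weights, we have
\[
\mc N_\kappa(h)=\cc\,h^D+O(h^{D-1/13}).
\]
\end{teono}
For Hilbert modular forms the main term is $wh^d/d!$, however $p$ splits in $F$. In particular, a lower bound of the shape found in \cite{birkbeck} is asymptotically sharp.

We can also leave the center of the weight space. Let $K=\Q_p$ in the first case and $K=F_{\mc P}$ in the second, with ramification index $e$ and residue field of order $q$. If $e<p-1$, the locally $K$-analytic characters $\eta$ of $1+\varpi\mc O_K$ form an open disc over $\C_p$, with a Lubin--Tate coordinate $y$. Let $y_u$ be the coordinate of $x\mapsto x^u$, and let
\[
\theta(\eta)=\frac{q-1}{q}\int_{\Z_p}v(y(\eta)-y_u)\,du.
\]
Let $\nu$ be the parallel algebraic weight $(n-1,n-3,\ldots,1-n)$. We prove the following (Theorem~\ref{teo: disc}).
\begin{teono}
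Suppose that $e<p-1$ and let $\lambda$ be an algebraic weight. For all $\eta$ outside a set of Hausdorff dimension $0$, the weight $\kappa=\lambda\cdot(\eta\circ\nu)$ satisfies
\[
\mc N_\kappa(h)\sim\cc\,\bigl(h/\theta(\eta)\bigr)^D.
\]
\end{teono}
For $\mc P$-adic forms on a Shimura curve these discs cover the whole weight space. Near the boundary we have $\theta(\eta)=\frac{q-1}{q}v(y(\eta))$, so the large slopes are asymptotically proportional to $v(y)$, as in the halo of \cite{lwx}. In general $\theta$ is the potential of the Haar measure on the closure of the integral weights, which for $\GL_2(\Q_p)$ are the zeros of the ghost series. An exceptional set cannot be avoided: for $n=2$ and a single prime, we show that the Weyl law fails on a dense $G_\delta$ subset of the closure of the algebraic weights (Proposition~\ref{prop: exceptional}).

In Section~\ref{sec: setting} we fix the notation and we state the facts that we quote about completed cohomology. In Section~\ref{sec: U} we define the $U$ operator and we bound its Newton polygon from below. To get the right constant in higher rank, we factor $U$ along a straight line in the building.

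Sections~\ref{sec: congruences} and~\ref{sec: classical} prove that the bound is nearly attained at large classical weights with very ramified nebentypus. As in \cite{ye}, we use the principal series types of \cite{roche}, and on them $U$ has an inverse of Atkin--Lehner type. A three circles argument, modeled on the frequency function of elliptic equations, then controls the elementary divisors of a moderately large power of $U$. To pass from elementary divisors to eigenvalues we must know that the eigenforms are not too congruent to each other. We deduce this from the product formula, in the way Murty and Pasten bound congruence numbers in \cite{mp}. Sturm's bound is replaced by a Rankin--Selberg argument, as in \cite{dk} and \cite{brumley}.

Section~\ref{sec: potential} contains some potential theory on the open disc, and in Section~\ref{sec: weyl} we prove the theorems. The coefficients of the Fredholm series are bounded by $1$ on the weight space, a fact that is also central in \cite{lwx}. The lower bound at the center and the upper bound at a ramified weight are exactly in the ratio that is extremal for a bounded function; for $K\neq\Q_p$ this relies on the valuation of the Lubin--Tate period. The size of the coefficients is then forced almost everywhere. Spreading a sharp asymptotic from one parameter to almost all of them by potential theory is an idea from scattering theory, see \cite{christiansen} and \cite{dinhvu}.

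Our method does not decide whether a prescribed weight, for example an algebraic one, is exceptional. When the weight space has dimension greater than $1$, we only treat the weights of the form \eqref{eq: weights}. Finally, for Shimura curves we use completed cohomology, and we do not compare its Fredholm series with that of the coherent sheaves of \cite{brasca}.

\section{Completed cohomology and weights}\label{sec: setting}
Let $n\geq2$ and let $p\geq\max(n,3)$ be a prime. We fix an isomorphism $\overline\Q_p\cong\C$. Let $F$ be a totally real field, let $\mc S$ be a non-empty set of primes of $F$ above $p$, and let $L=\prod_{\mc P\in\mc S}F_{\mc P}$. We fix a finite extension $K\subseteq\C_p$ of $\Q_p$, and we assume that each $F_{\mc P}$, for $\mc P\in\mc S$, is given as an unramified extension of $K$. This includes the two situations of the introduction. We write $\mc O$, $\varpi$, $q$, and $e$ for the ring of integers, a uniformizer, the residue cardinality, and the ramification index of $K$. Let $\Sigma$ be the set of $K$-algebra maps $L\to\C_p$. We set $d=|\Sigma|$, $D=dn(n-1)/2$, and $k_L=\mc O_L/\varpi$.

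\begin{notation}
The valuation $v$ is normalized by $v(\varpi)=1$. If $f$ is a vector or an operator, we define $v(f)$ by $\|f\|=|\varpi|^{v(f)}$. Implied constants may depend on the data fixed in this section and on the conductors of the finite order characters involved. Unless otherwise stated, they do not depend on $s$, $\lambda$, $k$, or $M$.
\end{notation}

\subsection{The groups}
We let $G$ be one of the following groups over $F$.
\begin{itemize}
\item[(S)] We have $n=2$ and $G=B^\ast/F^\ast$, where $B$ is a division quaternion algebra that splits at $\mc S$ and at exactly one infinite place.
\item[(Q)] The same, with $B$ totally definite.
\item[(U)] $G$ is a totally definite unitary group in $n$ variables, quasi-split at all finite places. It is attached to a CM extension $E/F$ that is unramified at all finite places and split above $p$.
\end{itemize}
In the first two cases we set $E=F$. The group $G_{\mc S}=\prod_{\mc P\in\mc S}G(F_{\mc P})$ is $\GL_n(L)$ in case (U). In the other cases it is $\PGL_2(L)$, and then matrices and groups of matrices stand for their images. We write $T$, $N^+$, and $N^-$ for the diagonal torus and for the upper and lower unipotent groups. Let $T_0=T(\mc O_L)$ and, for $c\geq1$, let $T_c$ be its subgroup of elements congruent to $1$ modulo $\varpi^c$. We have $T_0=\Delta\times T_1$, with $\Delta$ finite of order prime to $p$. The projection to $T_1$ is written $\langle\cdot\rangle$.

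We fix a neat level $H$ away from $\mc S$, which in case (U) is a product of local groups, hyperspecial at the inert places. We also fix a finite set of \emph{bad} rational primes, containing $p$, outside which all our data are unramified. Let $\mathfrak m$ be a maximal ideal, of residue characteristic $p$, of the Hecke algebra at the good places. We assume that the associated representation of the absolute Galois group of $E$ is absolutely irreducible. Let $\Pi$ be the localization at $\mathfrak m$ of the completed cohomology of level $H$, with scalars extended to $\C_p$. We take it in degree $1$ in case (S) and in degree $0$ otherwise. We fix a character $\omega$ of $\Delta$, and we replace $\Pi$ by the direct summand on which the scalar matrices in $\Delta$ act through $\omega$. We assume $\Pi\neq0$. The group $G_{\mc S}$ acts on $\Pi$ by isometries.

The following two standard properties are all that we need about $\Pi$. In particular, the assumptions on $E/F$ and on the finite places in case (U) only serve to quote \cite{labesse}.

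\smallskip\noindent
(P1) \emph{Before extending scalars, the dual of the unit ball of $\Pi$ is a finite projective module over the Iwasawa algebra of any compact open subgroup of $G_{\mc S}$.}

\smallskip\noindent
Indeed, $H$ is neat, and after localization at $\mathfrak m$ the cohomology with finite coefficients is concentrated in one degree. Suppose that $J=\Delta\ltimes J^+$, with $J^+$ open and pro-$p$. Then (P1) gives a $J$-equivariant isometry
\begin{equation}\label{eq: cofree}
\Pi\cong\bigoplus_\psi\mc C(J)_\psi^{\oplus w_\psi},\qquad \sum_\psi w_\psi=\dim\Pi^{J^+}.
\end{equation}
Here $\psi$ runs over the $|k_L^\ast|^{n-1}$ characters of $\Delta$ that agree with $\omega$ on scalars, and $\mc C(J)_\psi$ is the space of continuous functions with $f(xg)=\psi(x)f(g)$ for $x\in\Delta$. Moreover, $\vol(J^+)\dim\Pi^{J^+}$ does not depend on $J^+$. If $\Iw=\Delta\ltimes\Iw^+$ is the standard Iwahori subgroup, we set
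\[
w=|k_L^\ast|^{1-n}\dim\Pi^{\Iw^+}>0.
\]

Let $\mathbf X$ be the group of characters $x\mapsto\prod_{i,\sigma}\sigma(x_i)^{\lambda_{i\sigma}}$ of $T(L)$, with $\lambda\in(\Z^n)^\Sigma$. In cases (S) and (Q) we require $\lambda_{1\sigma}+\lambda_{2\sigma}=0$. For $\lambda$ dominant, let $V_\lambda$ be the algebraic representation of highest weight $\lambda$.

\smallskip\noindent
(P2) \emph{Let $J'\subseteq G_{\mc S}$ be compact open. Then $\Hom_{J'}(V_\lambda,\Pi)$ is a Hecke stable subspace of the classical cohomology of level $HJ'$ with coefficients in $V_\lambda^\vee$, and the Hecke algebra acts semisimply on it. Each system of eigenvalues comes from a unitary, regular algebraic, conjugate self-dual, cuspidal representation $\pi$ of $\GL_n(\mathbb A_E)$. The weight of $\pi$ is given by $\lambda$ and its conductor is bounded in terms of $HJ'$. The $\pi$-eigenspace of $\varinjlim_{J'}\Hom_{J'}(V_\lambda,\Pi)$ is a multiple of one irreducible generic representation of $G_{\mc S}$.}

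\smallskip\noindent
The first sentence is the description of the locally algebraic vectors given in \cite{emerton}. The rest follows from the Jacquet--Langlands correspondence, or from \cite[Corollaire~5.3]{labesse}, together with strong multiplicity one. Cuspidality is a consequence of our assumption on $\mathfrak m$.

\subsection{The weights}\label{subsec: weights}
A \emph{weight} is a locally $K$-analytic character $\kappa\colon T_0\to\C_p^\ast$ whose restriction to $\Delta$ is $\omega$. Let $\mc Z=\mathbf X\otimes\Z_p$, with its Haar probability measure. Every $s\in\mc Z$ defines the character $\langle x\rangle^s=\prod_{i,\sigma}\sigma(\langle x\rangle_i)^{s_{i\sigma}}$. The characters $\omega\langle\cdot\rangle^s$ form the closure of the set of algebraic weights that restrict to $\omega$.

We fix $\nu\in\mathbf X$ such that $\nu_{i\sigma}=\nu_i$ does not depend on $\sigma$, and such that $\nu_1>\cdots>\nu_n$ are distinct modulo $p$. Since $p\geq\max(n,3)$, we can take $\nu_i=n+1-2i$. Note that $\nu(x)=\prod_iN_{L/K}(x_i)^{\nu_i}$. Let $\mathfrak X$ be the rigid group, over $\C_p$, of locally $K$-analytic characters of $1+\varpi\mc O$. For $s\in\mc Z$ and $\eta\in\mathfrak X(\C_p)$ we consider the weight
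\begin{equation}\label{eq: weights}
\kappa(s,\eta)=\omega\cdot\langle\cdot\rangle^s\cdot\eta(\nu\langle\cdot\rangle).
\end{equation}
For $u\in\Z_p$, let $\eta_u\in\mathfrak X(\C_p)$ be $x\mapsto x^u$. We have $\kappa(s,\eta\eta_u)=\kappa(s+u\nu,\eta)$. If $\eta$ has finite order, its \emph{conductor} $c(\eta)$ is the least $c\geq1$ such that $\eta$ is trivial on $1+\varpi^c\mc O$.

Let $\D$ be the open unit disc, with the Lubin--Tate group law $\oplus$ attached to $\varpi$. By \cite[Proposition~3.1, Lemma~3.4, and Theorem~3.6]{fourier}, the variety of locally $K$-analytic characters of $\mc O$ is isomorphic to $\D$ over $\C_p$, as a rigid $\mc O$-module. A point $y$ with $v(y)>\frac1{q-1}$ corresponds to $x\mapsto\exp(\Omega x\log_{\rm LT}y)$, where the period $\Omega$ satisfies $v(\Omega)=\frac e{p-1}-\frac1{q-1}$. Let $m_0>\frac e{p-1}$ be an integer. Composing characters with $x\mapsto\exp(\varpi^{m_0}x)$, we get a finite \'etale Galois homomorphism $y\colon\mathfrak X\to\D$. Its kernel $\Gamma$ consists of the $q^{m_0-1}$ characters of conductor at most $m_0$. We set
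\[
y_u=y(\eta_u),\qquad \rho=m_0-\frac e{p-1}+\frac1{q-1},\qquad \mc E(y)=\int_{\Z_p}v(y-y_u)\,du.
\]
\begin{lemma}\label{lemma: coordinate}
We have $v(y_u-y_{u'})=\rho+v(u-u')$ and $\mc E(0)=m_0+\frac1{q-1}$. If $\eta$ has finite order and conductor $c>m_0$, then $v(y(\eta))=q^{m_0+1-c}/(q-1)<\rho$. For every $\eta$ of finite order we have
\begin{equation}\label{eq: fiber}
\frac{q-1}q\,\mc E(y(\eta))=\sum_{\eta'\in\eta\Gamma}q^{1-c(\eta')}.
\end{equation}
\end{lemma}
\begin{proof}
We have $y_u=\exp_{\rm LT}(u\varpi^{m_0}/\Omega)$, and $\exp_{\rm LT}$ is an isometry on the disc $v>\frac1{q-1}$. This gives the first formula. The second follows, since $\int_{\Z_p}v(u)\,du=\frac e{p-1}$. If $c>m_0$, then $y(\eta)$ is a torsion point of exact order $\varpi^{c-m_0}$, so it has the stated valuation. In this case $\mc E(y(\eta))=v(y(\eta))$ and both sides of \eqref{eq: fiber} are $q^{m_0-c}$. If $\eta\in\Gamma$, both sides are $1+(m_0-1)\frac{q-1}q$, because there are $q^{c-1}-q^{c-2}$ characters of conductor $c\geq2$.
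\end{proof}
\begin{defi}
We say that $\eta\in\mathfrak X(\C_p)$ is \emph{allowed} if it has finite order or if $e<p-1$. In the first case we set $\theta(\eta)=q^{1-c(\eta)}$. In the second we take $m_0=1$ and we set $\theta(\eta)=\frac{q-1}q\mc E(y(\eta))$. By \eqref{eq: fiber}, the two definitions agree when both apply.
\end{defi}

\section{The $U$ operator and its Hodge polygon}\label{sec: U}
We fix integers $a_1>\cdots>a_n$ and we let $t=\diag(\varpi^{a_1},\ldots,\varpi^{a_n})$. We set
\[
\cc=\frac{w}{D!\prod_{i<j}(a_i-a_j)^d},\qquad \Phi(x)=\int_0^x(z/\cc)^{1/D}dz.
\]
\begin{defi}
Let $N'\subseteq N^+(L)$ be a compact open subgroup, normalized by $T_0$, such that $tN't^{-1}\subseteq N'$. The space $S^\dagger_\kappa(N')$ of \emph{overconvergent forms of weight $\kappa$} consists of the locally $K$-analytic vectors of $\Pi$ that are fixed by $N'$ and on which $T_0$ acts through $\kappa$. On it we have the operator
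\[
Uf=\sum_{x\in N'/tN't^{-1}}xtf.
\]
\end{defi}
The non-zero eigenvalues of $U$ and their algebraic multiplicities do not depend on $N'$ (compare \cite{jacquet}). Indeed, let $N'\subseteq N''$, and choose $r$ with $t^rN''t^{-r}\subseteq N'$. The maps $\sum_{x\in N''/N'}x$ and $\sum_{x\in N'/t^rN''t^{-r}}xt^r$ between the two spaces commute with $U$, and both their compositions are $U^r$.

We will see that the valuations of these eigenvalues, with multiplicity, form a sequence $h_1(\kappa)\leq h_2(\kappa)\leq\cdots$ that tends to infinity (we complete it by $\infty$ if it is finite). We set
\[
\mc N_\kappa(h)=\#\{i: h_i(\kappa)\leq h\},\qquad \NP_\kappa(M)=h_1(\kappa)+\cdots+h_M(\kappa).
\]

\subsection{A line of Banach spaces}
Let $c\geq1$ be an integer. We say that $\tau\in\Q$ is \emph{generic} if $\tau(a_i-a_j)\notin\frac12\Z$ for all $i\neq j$. For such a $\tau$, let $J_\tau$ be the set of matrices $g$ over $L$ with $g_{ii}\in\mc O_L^\ast$ and
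\[
v(\sigma(g_{ij}))>\frac{c-1}2-\tau(a_i-a_j)\qquad(i\neq j,\ \sigma\in\Sigma).
\]
We choose compatible rational powers of $\varpi$. The condition says that the entries of $t^\tau gt^{-\tau}$ outside the diagonal have valuation greater than $\frac{c-1}2$. Hence $J_\tau$ is a compact open group of the form $\Delta\ltimes J_\tau^+$, with an Iwahori decomposition $J_\tau=N_\tau^-T_0N_\tau^+$. The smallest valuations permitted in the entries $(i,j)$ and $(j,i)$ add up to $c$, so
\begin{equation}\label{eq: volume}
\vol(J_\tau)=q^{-(c-1)D}\vol(\Iw).
\end{equation}
When $\tau$ grows, $N_\tau^+$ increases and $N_\tau^-$ decreases. They only change when $\tau$ crosses a non-generic number. We have $J_{\tau+1}=t^{-1}J_\tau t$.

Let $\mc B_\tau$ be the $D$-dimensional closed polydisc of the $z\in N^-(\C_p)^\Sigma$ such that $t^\tau zt^{-\tau}$ is integral, and let $\mc A_\tau$ be its Tate algebra. The group $N_\tau^-$ embeds in $\mc B_\tau$ via $\Sigma$. An element of $\mc A_\tau$ is determined by its restriction to $N_\tau^-$, because $L\otimes_K\C_p=\C_p^\Sigma$.
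\begin{lemma}\label{lemma: gauss}
For $g\in J_\tau$ and $z\in\mc B_\tau$ we have $gz\in(g\ast z)\,\mathsf h(g,z)\,N^+$, where $z\mapsto g\ast z$ is an automorphism of $\mc B_\tau$ and $\mathsf h(g,z)=\diag(g)\,\mathsf h'(g,z)$ is diagonal. The function $\mathsf h'$ is rigid analytic in $z$, and $v(\mathsf h'-1)>\frac{c-1}2$. If $z\in N_\tau^-$, then $\mathsf h'(g,z)\in T_c$.
\end{lemma}
\begin{proof}
After conjugation by $t^\tau$, the matrix $z$ is integral and $g=\diag(g)(1+Y)$, where $Y$ has zero diagonal and $v(Y)>\frac{c-1}2$. Then $gz=\diag(g)\,z\,(1+z^{-1}Yz)$, and we apply the Gauss decomposition to the last factor. If $z\in N_\tau^-$, we also have $v(z-1)>\frac{c-1}2$ after conjugation. Thus $v(\mathsf h'-1)>c-1$, and $\mathsf h'$ has entries in $L$.
\end{proof}
We say that $c$ is \emph{adapted} to $\kappa$ if one of the following conditions holds.
\begin{itemize}
\item[(a)] We have $\kappa=\chi\langle\cdot\rangle^s$, with $s\in\mc Z$ and $\chi$ trivial on $T_c$.
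\item[(b)] We have $c>1$, and $\kappa_{|T_c}$ extends to a rigid analytic character of the subgroup $v(x-1)\geq\frac{c-1}2$ of $T(\C_p)^\Sigma$.
\end{itemize}
In both cases $z\mapsto\kappa(\mathsf h(g,z))$ extends from $N_\tau^-$ to a unit of norm $1$ of $\mc A_\tau$, which depends continuously on $g$. In case (a) this follows from Lemma~\ref{lemma: gauss} and the binomial series. Condition (b) holds for all large $c$, uniformly in any affinoid family of weights.

Suppose that $c$ is adapted to $\kappa$. Let $S_\tau\subseteq S^\dagger_\kappa(N_\tau^+)$ be the space of the $f$ such that $z\mapsto zf$ extends from $N_\tau^-$ to an element of $\mc A_\tau\widehat\otimes\Pi$. We give it the norm of this extension. For a monomial $z^b=\prod_{i>j,\sigma}z_{ij\sigma}^{b_{ij\sigma}}$, we call $|b|=\sum b_{ij\sigma}(a_j-a_i)$ its \emph{degree}. The elements $\varpi^{-\tau|b|}z^b$ are an orthonormal basis of $\mc A_\tau$.
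\begin{lemma}\label{lemma: basis}
The space $S_\tau$ has an orthonormal basis indexed by monomials, with repetitions, whose degrees $\delta_1\leq\delta_2\leq\cdots$ satisfy
\begin{equation}\label{eq: degrees}
\delta_i=q^{1-c}(i/\cc)^{1/D}+O(1).
\end{equation}
If $\tau<\tau'$ and $J_\tau=J_{\tau'}$, the inclusion $S_\tau\to S_{\tau'}$ is diagonal in these bases, with entries $\varpi^{(\tau'-\tau)\delta_i}$.
\end{lemma}
\begin{proof}
We use \eqref{eq: cofree} for $J_\tau$. Let $f\in\mc C(J_\tau)_\psi$ be fixed by $N_\tau^+$ and of weight $\kappa$. It is determined by $f_{|N_\tau^-}$. The only condition on this restriction is that $f(xzx^{-1})=\psi\omega^{-1}(x)f(z)$ for $x\in\Delta$. We have $(zf)(g)=\kappa(\mathsf h(g,z))f(g\ast z)$. By Lemma~\ref{lemma: gauss}, $f$ belongs to $S_\tau$ if and only if $f_{|N_\tau^-}$ belongs to $\mc A_\tau$, and the two norms agree. This gives the basis, in which a monomial of character $\psi\omega^{-1}$ occurs $w_\psi$ times, and the last statement.

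The map that sends $b$ to the character of $z^b$ extends to a homomorphism from $\Z^D$ onto the group of characters of $\Delta$ that are trivial on scalars. Counting lattice points in a simplex, we see that the number of monomials of degree at most $h$ with a given character is
\[
\frac{|k_L^\ast|^{1-n}h^D}{D!\prod_{i<j}(a_i-a_j)^d}+O(h^{D-1}).
\]
By \eqref{eq: volume} we have $\sum w_\psi=q^{(c-1)D}\dim\Pi^{\Iw^+}$. So there are $\cc\,(q^{c-1}h)^D+O(h^{D-1})$ indices $i$ with $\delta_i\leq h$. This is \eqref{eq: degrees}.
\end{proof}
For $\tau<\tau'$ we set $\tr_{\tau,\tau'}=\sum_{x\in N^+_{\tau'}/N^+_\tau}x$. These maps are transitive, and $U=t\circ\tr_{\tau,\tau+1}$ on $S_\kappa^\dagger(N_\tau^+)$. Since $t^{-1}\mc B_\tau t=\mc B_{\tau+1}$, the map $t\colon S_{\tau+1}\to S_\tau$ is an isometry.
\begin{lemma}\label{lemma: trace}
Let $f\in S^\dagger_\kappa(N_\tau^+)$. Suppose that $z\mapsto zf$ extends from $N^-_{\tau'}$ to an element of norm at most $1$ of $\mc A_{\tau'}\widehat\otimes\Pi$. Then $\tr_{\tau,\tau'}f$ is in the unit ball of $S_{\tau'}$. In particular, $\tr_{\tau,\tau'}\colon S_\tau\to S_{\tau'}$ has norm at most $1$.
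\end{lemma}
\begin{proof}
We have $J_\tau\cap J_{\tau'}=N^-_{\tau'}T_0N^+_\tau$ and $N^+_{\tau'}/N_\tau^+=J_{\tau'}/(J_\tau\cap J_{\tau'})$. Let $z\in N^-_{\tau'}$, and let $x\in N^+_{\tau'}$ run over representatives of this quotient. The Iwahori decomposition of $x^{-1}z$ gives $x'\in N^+_{\tau'}$ such that $zx'=x\,(x^{-1}\ast z)\,\mathsf h(x^{-1},z)$. Since $x'\in z^{-1}x(J_\tau\cap J_{\tau'})$, the $x'$ are again representatives. Hence
\[
z\tr_{\tau,\tau'}f=\sum_x\kappa(\mathsf h(x^{-1},z))\;x\,(x^{-1}\ast z)f.
\]
By Lemma~\ref{lemma: gauss}, each term extends to $\mc B_{\tau'}$ with norm at most $1$.
\end{proof}

\subsection{The Fredholm series}
\begin{prop}\label{prop: fredholm}
There is an entire series $P(\kappa,X)=\sum_iP_i(\kappa)X^i$, with $P_0=1$, whose reciprocal roots are the non-zero eigenvalues of $U$, counted with multiplicity. The $P_i$ are rigid analytic functions of $\kappa$, bounded by $1$.
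\end{prop}
\begin{proof}
By Lemmas~\ref{lemma: basis} and~\ref{lemma: trace}, $U$ is an endomorphism of $S_\tau$ that factors through a compact inclusion $S_\tau\to S_{\tau'}$. Let $P(\kappa,X)$ be its Fredholm determinant. If $f\in S_\kappa^\dagger(N_\tau^+)$, Lemma~\ref{lemma: trace} shows that $U^rf=t^r\tr_{\tau,\tau+r}f$ is in $S_\tau$ for large $r$. So $S_\tau$ contains all the generalized eigenvectors with non-zero eigenvalue. In particular, $P$ does not depend on $c$ or on $\tau$. Using condition (b), we can make the same construction over an affinoid family of weights, so the $P_i$ are analytic by \cite{coleman}. Finally, $U$ does not increase the norm of $\Pi$, so its eigenvalues are integral.
\end{proof}
The Newton polygon of $P(\kappa,X)$ is $\NP_\kappa$. It is convex and non-decreasing.
\begin{prop}\label{prop: hodge}
Let $\kappa=\chi\langle\cdot\rangle^s$, with $s\in\mc Z$ and $\chi$ trivial on $T_c$. Then
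\[
v(P_M(\kappa))\geq\NP_\kappa(M)\geq q^{1-c}\Phi(M)-O(M).
\]
\end{prop}
\begin{proof}
Let $\varepsilon>0$. We choose generic numbers $\tau_0<\tau_1<\cdots<\tau_l=\tau_0+1$ such that the intervals $[\tau_j,\tau_{j+1}]$ that contain a non-generic number have total length less than $\varepsilon$. We have $U=t\circ\tr_{\tau_{l-1},\tau_l}\circ\cdots\circ\tr_{\tau_0,\tau_1}$, and every factor has norm at most $1$. On each of the other intervals the trace is the inclusion of Lemma~\ref{lemma: basis}, so
\[
v\bigl({\textstyle\bigwedge^M}\tr_{\tau_j,\tau_{j+1}}\bigr)=(\tau_{j+1}-\tau_j)\bigl(q^{1-c}\Phi(M)+O(M)\bigr).
\]
Only finitely many groups $J_\tau$ occur up to conjugation by $t$, so the implied constant does not depend on the subdivision. We have $v(P_M(\kappa))\geq v(\bigwedge^MU)$. Adding up and letting $\varepsilon\to0$, we get the bound for $v(P_M(\kappa))$. Since the bound is convex in $M$, it holds for the Newton polygon too.
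\end{proof}

\section{Congruences between classical forms}\label{sec: congruences}
We fix a compact open subgroup $J'\subseteq G_{\mc S}$. Let $k\geq2$, and let $\lambda$ be a dominant weight with $|\lambda_{i\sigma}|\leq C_0k$, for a fixed $C_0$. In this section the implied constants may depend on $J'$ and on $C_0$.

Consider the sum of the classical cohomology groups of level $HJ'$ (not localized at $\mathfrak m$), with coefficients in the Galois conjugates of $V_\lambda^\vee$. By Weyl's dimension formula, its dimension is $O(k^D)$. Let $\mc F$ be the set of cuspidal representations of $\GL_n(\mathbb A_E)$ whose system of eigenvalues occurs in it, and let $m_\pi$ be the multiplicity of this system. We have $\sum m_\pi=O(k^D)$. The elements of $\mc F$ have the properties of the representations $\pi$ in (P2), with $\lambda$ replaced by a conjugate. By \cite[Th\'eor\`eme~3.13]{clozel}, the group $\Aut(\C)$ permutes $\mc F$, and it preserves the $m_\pi$.

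Let $\mu=(\mu_{\mathfrak q})$ be a family of partitions with at most $n$ parts, almost all empty, indexed by the good primes $\mathfrak q$ of $E$. We set $\Nm\mu=\prod\Nm\mathfrak q^{|\mu_{\mathfrak q}|}$. Let $\alpha_\mu(\pi)$ be the product over $\mathfrak q$ of the Schur polynomial of $\mu_{\mathfrak q}$, evaluated at the Satake parameters of $\pi_{\mathfrak q}$. We will use the following facts.
\begin{enumerate}
\item The Satake isomorphism at $\mathfrak q$ is defined over $\Z[\Nm\mathfrak q^{\pm1/2}]$. Hence $\alpha_\mu(\pi)$ is the eigenvalue of a Hecke operator $\mathbf T_\mu$ of $G$ that has norm at most $1$ on $\Pi$.
\item The function $\pi\mapsto\Nm\mu^{(n-1)/2}\alpha_\mu(\pi)$ commutes with $\Aut(\C)$.
\item For some integer $C$, the number $\Nm\mu^{Ck}\alpha_\mu(\pi)$ is an algebraic integer. It is enough to check this for the elementary symmetric polynomials at one prime $\mathfrak q$. The corresponding operators preserve the integral cohomology after multiplication by $\Nm\mathfrak q^{O(k)}$, since the weights of $V_\lambda$ are $O(k)$.
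\item We have $|\alpha_\mu(\pi)|\leq\Nm\mu^{O(1)}$, since the Satake parameters are bounded by $\Nm\mathfrak q^{1/2}$, see \cite{js}.
\end{enumerate}
\begin{lemma}\label{lemma: independent}
There is $Y=k^{O(1)}$ such that the rows of the matrix $(\alpha_\mu(\pi))$, where $\pi\in\mc F$ and $\Nm\mu\leq2Y$, are linearly independent.
\end{lemma}
\begin{proof}
Let $\pi\neq\pi'$ be in $\mc F$. By Cauchy's identity, the series $\sum_\mu\alpha_\mu(\pi)\overline{\alpha_\mu(\pi')}\,\Nm\mu^{-z}$ is the Rankin--Selberg $L$-function $L(z,\pi\times\tilde\pi')$ without its factors at the bad primes. Both representations are conjugate self-dual, so $\pi'$ is not a twist of $\pi$ by a power of the norm. The series is therefore entire, by the appendix of \cite{mw}, and it has polynomial growth in vertical strips, by \cite{gs} and the Phragm\'en--Lindel\"of principle.

On the line $\operatorname{Re}z=3$, the finite part of the $L$-function is $O(1)$ by \cite{js}. The conductor of the pair is $O(1)$ by \cite{bh}. The archimedean components are tempered by \cite[Lemme~4.9]{clozel}, so the gamma factors are $\Gamma_{\mathbb R}(z+b)$ with $0\leq b=O(k)$. By the functional equation and Stirling's formula, our series is $O((k+|z|)^{C'})$ on the line $\operatorname{Re}z=-2$, for some $C'$.

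Let $\varphi\geq0$ be a smooth function supported in $[1/2,2]$, with $\varphi(1)=1$, and let
\[
G_{\pi\pi'}=\sum_\mu\alpha_\mu(\pi)\overline{\alpha_\mu(\pi')}\,\varphi(\Nm\mu/Y).
\]
Mellin inversion and a shift to $\operatorname{Re}z=-2$ give $G_{\pi\pi'}=O(k^{C'}Y^{-2})$ for $\pi\neq\pi'$. We fix a good prime $\mathfrak q$ and we take $Y=\Nm\mathfrak q^{nj}$. The partition $(j,\ldots,j)$ at $\mathfrak q$ has $|\alpha_\mu(\pi)|=1$, so $G_{\pi\pi}\geq1$. Since $|\mc F|=O(k^D)$, the matrix $(G_{\pi\pi'})$ is diagonally dominant, and hence invertible, for a suitable $Y=k^{O(1)}$.
\end{proof}
If $\Lambda\subseteq\Lambda'$ are free $\mc O_{\C_p}$-modules of the same finite rank, we write $[\Lambda':\Lambda]$ for the valuation of the determinant of the inclusion.
\begin{prop}\label{prop: congruences}
Let $S\subseteq\Hom_{J'}(V_\lambda,\Pi)$ be a Hecke stable subspace, and let $e_\pi$ be the projection onto its $\pi$-eigenspace. Let $\Lambda\subseteq S$ be a free $\mc O_{\C_p}$-lattice that is stable under the $\mathbf T_\mu$, and let $\widetilde\Lambda=\bigoplus_\pi e_\pi\Lambda$. Then
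\[
[\widetilde\Lambda:\Lambda]=O(k^{D+1}\log k).
\]
\end{prop}
\begin{proof}
We list the elements $\pi_1,\pi_2,\ldots$ of $\mc F$ so that their multiplicities satisfy $m_1\geq m_2\geq\cdots$. By column operations over $\mc O_{\C_p}$, we put the matrix of Lemma~\ref{lemma: independent} in triangular form. We obtain integral combinations $\mathbf T_j$ of the $\mathbf T_\mu$ such that $\mathbf T_j$ has eigenvalue $0$ at $\pi_i$ for $i<j$, and eigenvalue $\beta_j\neq0$ at $\pi_j$. For every $r$, the sum $\sum_{j\leq r}v(\beta_j)$ is the least valuation of an $r\times r$ minor of the first $r$ rows.

Let $S_j=e_{\pi_j}S$, and filter $S$ by the subspaces $S_{\geq j}=\bigoplus_{i\geq j}S_i$. The $j$-th graded pieces of $\widetilde\Lambda$ and of $\Lambda$ are $e_{\pi_j}\Lambda$ and $e_{\pi_j}(\Lambda\cap S_{\geq j})$. Since $\mathbf T_j\Lambda\subseteq\Lambda\cap S_{\geq j}$, the second contains $\beta_j$ times the first. Hence
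\[
[\widetilde\Lambda:\Lambda]\leq\sum_jm_jv(\beta_j)=\sum_{l\geq1}\ \sum_{j\leq r_l}v(\beta_j),
\]
where $r_l$ is the number of indices $j$ with $m_j\geq l$.

Fix $l$ and let $r=r_l$. The set $\{\pi_1,\ldots,\pi_r\}$ is stable under $\Aut(\C)$. Let $x$ be a non-zero $r\times r$ minor of the first $r$ rows. By fact (2), $x^2$ is a rational number. By facts (3) and (4), and since $r=O(k^D)$, its numerator is at most $k^{O(kr)}$ in absolute value. Thus $\sum_{j\leq r}v(\beta_j)\leq v(x)=O(rk\log k)$. We conclude because $\sum_lr_l=\sum_jm_j=O(k^D)$.
\end{proof}

\section{Classical forms with very ramified nebentypus}\label{sec: classical}
We fix an integer $m>a_1-a_n$ and a character $\eta_\ast\in\mathfrak X(\C_p)$ of finite order and conductor $2m$. Let $\lambda\in\mathbf X$ satisfy
\begin{equation}\label{eq: lambda}
\lambda_{i\sigma}-\lambda_{i+1,\sigma}\geq k,\qquad|\lambda_{i\sigma}|\leq C_0k.
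\end{equation}
We write $\kappa=\kappa(\lambda,\eta_\ast)=\lambda\chi$, where $\chi=(\chi_1,\ldots,\chi_n)$ is a character of $T_0/T_{2m}$. Each $F_{\mc P}/K$ is unramified, so the norm is surjective on every higher unit group. As $p\nmid\nu_i-\nu_j$, it follows that $\chi_i/\chi_j$ is non-trivial on $1+\varpi^{2m-1}\mc O_{F_{\mc P}}$, for all $i\neq j$ and all $\mc P\in\mc S$.

Let $J$ be the group of the matrices in $\GL_n(\mc O_L)$ that are diagonal modulo $\varpi^m$. It is the group $J_\tau$ for $c=2m$ and $\tau>0$ small, and we write $N_J^\pm=J\cap N^\pm$. The rule $g\mapsto\prod\chi_i(g_{ii})$ extends $\chi$ to a character of $J$. Note that $tJt^{-1}$ and $t^{-1}Jt$ are contained in $\GL_n(\mc O_L)$.

The group $G_{\mc S}$ acts smoothly on $\varinjlim_{J'}\Hom_{J'}(V_\lambda,\Pi)$ by $g\cdot\phi=g\circ\phi\circ g^{-1}$. Let $S$ be the subspace on which $J$ acts through $\chi$, and let $e_\chi$ be the projector onto $S$. Let $Q$ be the index of $tN_J^+t^{-1}$ in $N_J^+$, which is also that of $t^{-1}N_J^-t$ in $N_J^-$. By the Iwahori decomposition, we have the following endomorphisms of $S$:
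\begin{align*}
U\phi&=\lambda(t)\,Q\,e_\chi(t\cdot\phi)=\lambda(t)\sum_{x\in N_J^+/tN_J^+t^{-1}}xt\cdot\phi,\\
U'\phi&=\lambda(t)^{-1}Q\,e_\chi(t^{-1}\cdot\phi)=\lambda(t)^{-1}\sum_{x\in N_J^-/t^{-1}N_J^-t}xt^{-1}\cdot\phi.
\end{align*}
Evaluation at a highest weight vector of $V_\lambda$ is a map $S\to S^\dagger_\kappa(N_J^+)$ that commutes with $U$. It is injective, because this vector generates $V_\lambda$ under $J$.

The next lemma is a special case of the theory of \cite{roche}. We include the short proof.
\begin{lemma}\label{lemma: inverse}
We have $U'U=Q$. Furthermore, $U$ acts by a scalar on each Hecke eigenspace of $S$.
\end{lemma}
\begin{proof}
We have $U'U=Q\sum_xe_\chi xe_\chi$, where $x$ runs over $t^{-1}N_J^+t/N_J^+$. So we must show that $e_\chi xe_\chi=0$ if $x\notin N_J^+$. It suffices to find $g\in J\cap x^{-1}Jx$ with $\chi(xgx^{-1})\neq\chi(g)$.

We work in a factor $F_{\mc P}$ in which $x\notin N_J^+$. We write $x=1+Y$, with $v(Y)=v(Y_{ij})=m-b$ and $1\leq b\leq a_1-a_n$. Let $g=1+zE_{ji}$, where $E_{ji}$ is the elementary matrix and $v(z)\geq m+b-1$. Since $b<m$, we have
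\[
xgx^{-1}\equiv1+zE_{ji}+z(YE_{ji}-E_{ji}Y)\pmod{\varpi^{2m}}.
\]
Thus $xgx^{-1}\in J$ and $\chi(xgx^{-1})=(\chi_i/\chi_j)(1+zY_{ij})$. For a suitable $z$ this differs from $\chi(g)=1$.

By (P2), a Hecke eigenspace of $S$ is a multiple of $e_\chi\mc V$, where $\mc V$ is an irreducible smooth representation. A vector of $e_\chi\mc V$ that vanishes in the Jacquet module $\mc V_{N^+}$ is killed by a power of $U$, so it is zero. Hence $e_\chi\mc V$ embeds in the $\chi$-eigenspace of $T_0$ on $\mc V_{N^+}$. If this eigenspace is not zero, $\mc V$ embeds in a principal series. The Weyl conjugates of $\chi$ are distinct, so the eigenspace has dimension $1$ by the geometric lemma.
\end{proof}
We give $V_\lambda$ a norm that is invariant under $\GL_n(\mc O_{\C_p})^\Sigma$ and has an orthonormal basis of weight vectors. Let $\tilde t$ be the operator $\lambda(t)t^{-1}$ on $V_\lambda$. It multiplies a vector of weight $\lambda-\beta$ by $\beta(t)$, and we call $v(\beta(t))$ the \emph{degree} of this vector. For $\phi\in S$ and $j\in\{-1,0,1\}$ we set
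\[
v_j(\phi)=v(\phi\circ\tilde t^{-j}).
\]
\begin{lemma}\label{lemma: norms}
There is a basis $\phi_1,\phi_2,\ldots$ of $S$, and there are integers $\delta_1\leq\delta_2\leq\cdots$, such that
\begin{equation}\label{eq: orthogonal}
v_j\Bigl(\sum_ix_i\phi_i\Bigr)=\min_i\,(v(x_i)-j\delta_i).
\end{equation}
The terms at most $k$ of this sequence are the same as those of the sequence of Lemma~\ref{lemma: basis} for the group $J$. For $j=-1,0$ we have
\begin{equation}\label{eq: shift}
v_j(\phi)\leq v_{j+1}(U\phi)\leq v_j(\phi)+v(Q).
\end{equation}
\end{lemma}
\begin{proof}
We use \eqref{eq: cofree} for $J$. An element of $S$ with values in $\mc C(J)_\psi$ has the form $\phi(x)(g)=\chi(g)\ell(gx)$. Here $\ell$ is any linear form supported on the weights $\lambda-\beta$ with $\beta^{-1}_{|\Delta}=\psi\omega^{-1}$. For $g\in J$, the matrix $t^{-j}gt^j$ acts on $V_\lambda$ by an isometry, so $v_j(\phi)=v(\ell\circ\tilde t^{-j})$. The duals of the weight vectors then give the basis, and the $\delta_i$ are their degrees. The kernel of the map from the Verma module to $V_\lambda$ is generated by vectors of degree at least $\min(\lambda_{i\sigma}-\lambda_{i+1,\sigma})+1>k$. So in degree at most $k$ the weights of $V_\lambda$ match the monomials $z^b$, with the same degrees and the same condition on $\psi$.

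We have $U\phi=\sum_xxt\circ\phi\circ\tilde tx^{-1}$, so
\[
U\phi\circ\tilde t^{-j-1}=\sum_xxt\circ(\phi\circ\tilde t^{-j})\circ(t^{-j-1}x^{-1}t^{j+1}).
\]
For $j=-1,0$ the outer factors are isometries, which gives the first inequality of \eqref{eq: shift}. In the same way $v_j(U'\phi)\geq v_{j+1}(\phi)$. We apply this to $U\phi$ and use Lemma~\ref{lemma: inverse} to get the second inequality.
\end{proof}
From now on we measure operators on $S$ using $v_0$.
\begin{lemma}\label{lemma: frequency}
For $r\geq1$ and $M\leq\dim S$ we have
\[
v\bigl({\textstyle\bigwedge^M}U^r\bigr)\leq r\sum_{i\leq M}\delta_i+Mr^2v(Q).
\]
\end{lemma}
\begin{proof}
For $\phi\neq0$, let $\operatorname{fr}(\phi)=v_0(\phi)-v_1(\phi)$. By \eqref{eq: orthogonal}, the function $j\mapsto v_j(\phi)$ is concave, so $v_{-1}(\phi)\leq v_0(\phi)+\operatorname{fr}(\phi)$. Using \eqref{eq: shift}, we get
\[
v_0(U\phi)\leq v_0(\phi)+\operatorname{fr}(\phi)+v(Q).
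\]
Since $v_1(U\phi)\geq v_0(\phi)$, this also gives $\operatorname{fr}(U\phi)\leq\operatorname{fr}(\phi)+v(Q)$. By induction,
\[
v_0(U^r\phi)\leq v_0(\phi)+r\operatorname{fr}(\phi)+r^2v(Q).
\]
On the span of $\phi_1,\ldots,\phi_i$ we have $\operatorname{fr}\leq\delta_i$. This span has dimension $i$, so the $i$-th smallest valuation of an elementary divisor of $U^r$ is at most $r\delta_i+r^2v(Q)$. We sum over $i\leq M$.
\end{proof}
\begin{prop}\label{prop: classical}
Suppose that $k$ is large and that $M\leq\cc k^D$. Then
\[
\NP_\kappa(M)=q^{1-2m}\Phi(M)+O(k^{D+1/2}\log k).
\]
\end{prop}
\begin{proof}
The lower bound is Proposition~\ref{prop: hodge}. By Lemma~\ref{lemma: norms} and \eqref{eq: degrees}, we have $M\leq\dim S$, $\delta_M\leq k$, and $\sum_{i\leq M}\delta_i=q^{1-2m}\Phi(M)+O(M)$.

The unit ball $\Lambda$ of $v_0$ is stable under the $\mathbf T_\mu$. We apply Proposition~\ref{prop: congruences}, with $J'$ the principal congruence subgroup of level $\varpi^{2m}$, and we set $R=[\widetilde\Lambda:\Lambda]$. By Lemma~\ref{lemma: inverse}, $U$ is given by a diagonal matrix $U_0$ in a suitable basis of $\widetilde\Lambda$. In a basis of $\Lambda$ it is $W^{-1}U_0W$, where $W$ is integral and $v(\det W)=R$. The minors of $W^{-1}$ are, up to sign, minors of $W$ divided by $\det W$. Since the eigenvalues of $U$ on $S$ are among the reciprocal roots of $P(\kappa,X)$, we obtain
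\[
v\bigl({\textstyle\bigwedge^M}U^r\bigr)\geq v\bigl({\textstyle\bigwedge^M}U_0^r\bigr)-R\geq r\NP_\kappa(M)-R.
\]
With Lemma~\ref{lemma: frequency}, this gives $\NP_\kappa(M)\leq\sum_{i\leq M}\delta_i+Mr\,v(Q)+R/r$. We have $R=O(k^{D+1}\log k)$, and we take $r=\lceil\sqrt k\rceil$.
\end{proof}

\section{Potential theory on the disc}\label{sec: potential}
We use the notation of Section~\ref{subsec: weights}, and we write $\mc E_0=\mc E(0)$. Let $\mathbf C$ be a complete and algebraically closed extension of $\C_p$. Points of $\D$ are taken with values in $\mathbf C$.

For $y\in\D$, let $\gamma(y)=\max_uv(y-y_u)$. If the maximum is attained at $u_0$, then $v(y-y_u)=\min(\gamma(y),\rho+v(u-u_0))$. Hence $\mc E(y)$ is a strictly increasing function of $\gamma(y)$, and
\[
\min(v(y),\rho)\leq\mc E(y)\leq\mc E_0,
\]
with $\mc E(y)=v(y)$ if $v(y)<\rho$. We have $v(y\ominus y')=v(y-y')$, and the $y_u$ form a subgroup of $\D$. So $\mc E(y\oplus y_u)=\mc E(y)$, and
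\begin{equation}\label{eq: ultrametric}
\mc E(y')>\mc E(y)\quad\text{implies}\quad\mc E(y'\ominus y)=\mc E(y).
\end{equation}
Let $g\in\mc O_{\mathbf C}[[y]]$ be non-zero. Weierstrass preparation on an increasing sequence of closed discs gives the Poisson--Jensen formula
\begin{equation}\label{eq: jensen}
v(g(y))=\mu(g)+\sum_\zeta v(y-\zeta).
\end{equation}
Here $\zeta$ runs over the zeros of $g$ in $\D$, with multiplicity, and $\mu(g)\geq0$ is the infimum of the valuations of the coefficients.

Our first lemma is a $p$-adic two constants theorem.
\begin{lemma}\label{lemma: two constants}
Let $g\in\mc O_{\mathbf C}[[y]]$ and let $A$ be a real number. If $v(g(y_u))\geq A\mc E_0$ for all $u\in\Z_p$, then $v(g(y))\geq A\mc E(y)$ for all $y\in\D$.
\end{lemma}
\begin{proof}
We may assume $A>0$. Let $\Psi_i(y)=\prod_{u=0}^{i-1}(y-y_u)$ and let $l=\lceil A\rceil$. By division we have $g=\sum_{i<l}b_i\Psi_i+\Psi_lg_1$, where the $b_i$ and $g_1$ are integral. For all $u\in\Z_p$, Lemma~\ref{lemma: coordinate} gives
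\[
v(\Psi_i(y_u))\geq v(\Psi_i(y_i))=i\rho+v(i!),
\]
and the right hand side is at most $i\mc E_0$. Evaluating at $y_0,y_1,\ldots$, we find by induction that $v(b_i\Psi_i(y_i))\geq A\mc E_0$. So $v(b_i)\geq(A-i)\mc E_0\geq(A-i)\mc E(y)$ for $i<l$.

Fix $y$. The integers are equidistributed in $\Z_p$, and $u\mapsto v(y-y_u)$ is an increasing limit of locally constant functions. Hence $v(\Psi_i(y))\geq i\mc E(y)-o(i)$. It follows that $v(g(y))\geq A\mc E(y)-o(A)$, with an error that does not depend on $g$. We apply this to $g^r$, divide by $r$, and let $r\to\infty$.
\end{proof}
The next lemma says that if this bound is nearly attained at one point, then it is nearly attained on average.
\begin{lemma}\label{lemma: harnack}
In the situation of Lemma~\ref{lemma: two constants}, suppose that $v(g(y_\ast))\leq(A+B)r_\ast$ for some $B\geq0$ and some point $y_\ast$ of valuation $r_\ast<\rho$. Then $g$ has at most $A+B$ zeros of valuation at least $r_\ast$. For every $y$ with $v(y)>r_\ast$ we have
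\[
\int_{\Z_p}v(g(y\oplus y_u))\,du\leq A\mc E(y)+2\mc E_0B.
\]
\end{lemma}
\begin{proof}
Let $\mu=\mu(g)$ and let $b(\zeta)=\min(1,v(\zeta)/r_\ast)$. We evaluate \eqref{eq: jensen} at $y_\ast$, and we integrate it over the $y_u$. This gives
\[
\frac\mu{r_\ast}+\sum_\zeta b(\zeta)\leq A+B,\qquad\mu+\sum_\zeta\mc E(\zeta)\geq A\mc E_0.
\]
The first inequality bounds the number of zeros. Let $b'(\zeta)=\mc E_0b(\zeta)-\mc E(\zeta)$. We have $b'(\zeta)\geq0$ and, since $r_\ast<\mc E_0$, the two inequalities imply $\sum b'(\zeta)\leq\mc E_0B$.

We claim that $\mc E(\zeta\ominus y)\leq\mc E(y)b(\zeta)+b'(\zeta)$. Note that $\mc E(y)>r_\ast$. If $v(\zeta)<r_\ast$, the left hand side is $v(\zeta)=r_\ast b(\zeta)$ and the claim is clear. Otherwise $b(\zeta)=1$. If $\mc E(\zeta)>\mc E(y)$ we use \eqref{eq: ultrametric}, and if $\mc E(\zeta)\leq\mc E(y)$ the right hand side is at least $\mc E_0$. This proves the claim. By \eqref{eq: jensen}, the integral of the statement is
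\[
\mu+\sum_\zeta\mc E(\zeta\ominus y)\leq\mc E(y)\Bigl(\frac\mu{r_\ast}+\sum_\zeta b(\zeta)\Bigr)+\mc E_0B\leq A\mc E(y)+2\mc E_0B.\qedhere
\]
\end{proof}
Finally, we need to compare averages over points with averages over small polydiscs.
\begin{lemma}\label{lemma: polydisc}
Let $g\in\mc O_{\mathbf C}\langle x_1,\ldots,x_r\rangle$ and let $j\geq1$. For $x\in\Z_p^r$, let $v^{(j)}(g,x)$ be the Gauss valuation of $g$ on $x+p^j\mc O_{\mathbf C}^r$. Then
\[
\int_{\Z_p^r}v(g(x))\,dx\leq(1-p^{-j})^{-r}\int_{\Z_p^r}v^{(j)}(g,x)\,dx.
\]
\end{lemma}
\begin{proof}
Let $r=1$. Both integrals are additive in $g$, so by Weierstrass preparation we may assume that $g$ is an integral constant, where the statement is clear, or that $g=x-\zeta$. If $v(x-\zeta)\leq je$ for all $x\in\Z_p$, the two integrals are equal. Otherwise the second one is $e\sum_{i=1}^jp^{-i}$, and the first one is at most $e\sum_{i\geq1}p^{-i}$. This proves the case $r=1$.

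In general we apply this to one variable at a time, using Fubini's theorem. At the $i$-th step we replace $x_i$ by $x_i+p^j\xi_i$, where $\xi_i$ is a unit, with transcendental reduction, in an extension of the field of coefficients.
\end{proof}

\section{The Weyl law}\label{sec: weyl}
\begin{teo}\label{teo: weyl}
Let $\eta\in\mathfrak X(\C_p)$ be allowed.
\begin{enumerate}
\item For every $s\in\mc Z$ we have $\NP_{\kappa(s,\eta)}(M)\geq\theta(\eta)\Phi(M)-O(M)$.
\item For almost every $s\in\mc Z$ we have, as $h\to\infty$,
\[
\mc N_{\kappa(s,\eta)}(h)=\cc\,\theta(\eta)^{-D}h^D+O(h^{D-1/13}),
\]
where the implied constant depends on $s$ and on $\eta$.
\end{enumerate}
\end{teo}
The first theorem of the introduction is the case $\eta=1$.
\begin{proof}[Proof of (1)]
If $\eta$ has finite order, this is Proposition~\ref{prop: hodge}. Otherwise $m_0=1$ and $\mathfrak X=\D$. By Proposition~\ref{prop: fredholm}, the function $\eta\mapsto P_M(\kappa(s,\eta))$ is given by an integral power series. At $y_u$ it has valuation at least $\Phi(M)-O(M)$, by Proposition~\ref{prop: hodge} with $c=1$. We have $\theta=\mc E/\mc E_0$, so Lemma~\ref{lemma: two constants} gives the bound for $v(P_M)$. By convexity it holds for the Newton polygon.
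\end{proof}
Proposition~\ref{prop: classical} does not tell us which coefficient of the Fredholm series is large, so we treat several of them at once. We choose $\mathbf C$ so that it contains a unit $\xi$ whose reduction is transcendental over $\overline{\mathbb F}_p$. For a large integer $M$ we set
\[
f_M(\kappa)=\sum_{i=M}^{2M}P_i(\kappa)\xi^i,\qquad k=\lceil(2M/\cc)^{1/D}\rceil,\qquad\epsilon=M^{-1/(4D)}\log M.
\]
For a weight with values in $\C_p$ we have
\begin{equation}\label{eq: f}
v(f_M(\kappa))=\min_{M\leq i\leq2M}v(P_i(\kappa))\geq\NP_\kappa(M).
\end{equation}
Let $m_0>\frac e{p-1}$, and let $\lambda_0\in\mathbf X$ have entries at most $k$ in absolute value. The function $\eta\mapsto\prod_{\eta'\in\eta\Gamma}f_M(\kappa(\lambda_0,\eta'))$ is invariant under $\Gamma$ and bounded by $1$. So it descends to a series $g_M\in\mc O_{\mathbf C}[[y]]$.
\begin{prop}\label{prop: extremal}
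Let $r_0>0$. There is $r_\ast<r_0$ such that, for all large $M$ and uniformly in $\lambda_0$, the series $g_M$ satisfies the hypotheses of Lemmas~\ref{lemma: two constants} and~\ref{lemma: harnack} with
\[
A=\frac{q-1}q\,\Phi(M)+O(M),\qquad B=O(\epsilon\,\Phi(M)).
\]
\end{prop}
\begin{proof}
The fiber over $y_u$ is $\eta_u\Gamma$. By Proposition~\ref{prop: hodge} and \eqref{eq: fiber}, we have
\[
v(g_M(y_u))\geq\sum_{\eta'\in\Gamma}q^{1-c(\eta')}\Phi(M)-O(M)=\frac{q-1}q\,\mc E_0\Phi(M)-O(M).
\]
This gives $A$.

We choose $m>a_1-a_n$ such that $2m>m_0$ and $r_\ast=q^{m_0+1-2m}/(q-1)$ is less than $r_0$. Let $\eta_\ast$ be any character of conductor $2m$. The weight $\lambda=\lambda_0+3k\nu$ satisfies \eqref{eq: lambda}. Let $\kappa=\kappa(\lambda,\eta_\ast)=\kappa(\lambda_0,\eta_\ast\eta_{3k})$. Since $\Phi(M)\asymp k^{D+1}$, Proposition~\ref{prop: classical} gives
\[
\NP_\kappa(i)=q^{1-2m}\Phi(i)+O(\epsilon^2\Phi(M))\qquad(M\leq i\leq2M).
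\]
For $l\leq M/2$ we have $\Phi(M)-2\Phi(M+l)+\Phi(M+2l)\gg(l/M)^2\Phi(M)$. So $\NP_\kappa$ can be affine on $[M,M+2l]$ only if $l=O(\epsilon M)$. It therefore has a vertex $i$ with $M\leq i\leq M+O(\epsilon M)$. At a vertex we have $v(P_i(\kappa))=\NP_\kappa(i)$, so
\[
v(f_M(\kappa))\leq q^{1-2m}\Phi(M)(1+O(\epsilon)).
\]
All the $q^{m_0-1}$ elements of $\eta_\ast\Gamma$ have conductor $2m$, and we add up these bounds. The point $y_\ast=y(\eta_\ast\eta_{3k})$ has valuation $r_\ast<\rho$, by Lemma~\ref{lemma: coordinate}, and
\[
v(g_M(y_\ast))\leq q^{m_0-2m}\Phi(M)(1+O(\epsilon))=\frac{q-1}q\,r_\ast\Phi(M)(1+O(\epsilon)).
\]
This gives $B$, since $M=O(\epsilon\Phi(M))$.
\end{proof}
\begin{proof}[Proof of Theorem~\ref{teo: weyl} (2)]
If $\eta$ has finite order we choose $m_0\geq c(\eta)$, and otherwise we take $m_0=1$. In both cases the elements of $\eta\Gamma$ are allowed, and $y=y(\eta)$ satisfies $\frac{q-1}q\mc E(y)=\sum_{\eta'\in\eta\Gamma}\theta(\eta')$. By Proposition~\ref{prop: extremal}, with $r_0\leq v(y)$, and Lemma~\ref{lemma: harnack}, we have
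\[
\sum_{\eta'\in\eta\Gamma}\int_{\Z_p}v\bigl(f_M(\kappa(\lambda_0+u\nu,\eta'))\bigr)\,du\leq\sum_{\eta'\in\eta\Gamma}\theta(\eta')\Phi(M)+O(\epsilon\Phi(M)).
\]
By part (1) and \eqref{eq: f}, the term of $\eta'$ on the left is at least $\theta(\eta')\Phi(M)-O(M)$. So the inequality holds term by term. Writing $\mathsf f(s)=f_M(\kappa(s,\eta))$ and $\theta=\theta(\eta)$, we obtain
\begin{equation}\label{eq: line}
\int_{\Z_p}v(\mathsf f(\lambda_0+u\nu))\,du\leq\theta\Phi(M)+O(\epsilon\Phi(M)).
\end{equation}

We now pass from lines to $\mc Z$. We choose $j$, with $p^j\asymp k$, such that every class of $\mathbf X/p^j\mathbf X$ has a representative $\lambda_0$ with entries at most $k$ in absolute value. There is a fixed $j_0$ such that the exponential series extends $s\mapsto\langle\cdot\rangle^s$ to an analytic family over $\mathbf X\otimes p^{j_0}\mc O_{\C_p}$. By Proposition~\ref{prop: fredholm}, on each coset of $p^{j_0}\mc Z$ the function $\mathsf f$ is given by an integral convergent power series. Let $v^{(j)}(\mathsf f,s)$ be its Gauss valuation on $s+\mathbf X\otimes p^j\mc O_{\mathbf C}$. This is at most $v(\mathsf f(s))$, and it only depends on $s$ modulo $p^j$. For each $u$, the elements $\lambda_0+u\nu$ represent $\mc Z/p^j\mc Z$. Averaging \eqref{eq: line} over $\lambda_0$, we see that $\int_{\mc Z}v^{(j)}(\mathsf f,s)\,ds$ is bounded by the right hand side of \eqref{eq: line}. We apply Lemma~\ref{lemma: polydisc} on each coset, with $j-j_0$ in place of $j$. Since $p^{-j}=O(\epsilon)$, we get, by \eqref{eq: f},
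\begin{equation}\label{eq: mean}
\int_{\mc Z}\NP_{\kappa(s,\eta)}(M)\,ds\leq\theta\Phi(M)+O(\epsilon\Phi(M)).
\end{equation}

Let $M_i=i^{13D}$. By part (1), \eqref{eq: mean}, and Markov's inequality, the set of the $s$ such that
\[
|\NP_{\kappa(s,\eta)}(M_i)-\theta\Phi(M_i)|>i^{-2}\Phi(M_i)
\]
has measure $O(i^{-5/4}\log i)$. By the Borel--Cantelli lemma, almost every $s$ belongs to only finitely many of these sets. Fix such an $s$, and let $\kappa=\kappa(s,\eta)$. Since $M_{i+1}-M_i\asymp M_i/i$, the mean slope of $\NP_\kappa$ on $[M_i,M_{i+1}]$ is $\theta\Phi'(M_i)(1+O(1/i))$. If $M_i<M\leq M_{i+1}$, the slope $h_M(\kappa)$ lies between the mean slopes on the two neighboring intervals. Hence
\[
h_M(\kappa)=\theta\,(M/\cc)^{1/D}\bigl(1+O(M^{-1/(13D)})\bigr),
\]
which is equivalent to the statement.
\end{proof}

On a disc through an algebraic weight, the exceptional set is much smaller than a null set.
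\begin{teo}\label{teo: disc}
Suppose that $e<p-1$ and let $\lambda_0\in\mathbf X$. There is a subset of $\mathfrak X(\C_p)=\D(\C_p)$, of Hausdorff dimension $0$, outside which we have
\[
\mc N_{\kappa(\lambda_0,\eta)}(h)\sim\cc\,\theta(\eta)^{-D}h^D\qquad(h\to\infty).
\]
\end{teo}
\begin{proof}
We take $m_0=1$. It is enough to treat the disc $v(y)\geq r_0$, for a fixed $r_0>0$. Let $g=g_M$, $A$, $B$, and $r_\ast$ be as in Proposition~\ref{prop: extremal}. We choose $j$ with $p^j\asymp\epsilon^{-1/2}$. Given $y$, let $\D_j$ be the disc $v(y'-y)\geq\rho+je$, and let $v(g,\D_j)$ be the Gauss valuation of $g$ on it. We define $\D_{j-1}$ in the same way.

By Lemmas~\ref{lemma: two constants} and~\ref{lemma: harnack}, the function $u\mapsto v(g(y\oplus y_u))-A\mc E(y)$ is non-negative and its integral is $O(\epsilon A)$. We have $y\oplus y_u\in\D_j$ for $u\in p^j\Z_p$, so
\[
v(g,\D_j)\leq A\mc E(y)+O(\epsilon^{1/2}A).
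\]
On $\D_{j-1}$ we have $\mc E\geq\int\min(\rho+(j-1)e,v(y-y_u))\,du\geq\mc E(y)-O(p^{-j})$. So Lemma~\ref{lemma: two constants} gives
\[
v(g,\D_{j-1})\geq A\mc E(y)-O(\epsilon^{1/2}A).
\]
By \eqref{eq: jensen}, the difference $v(g,\D_j)-v(g,\D_{j-1})$ is at least $e$ times the number of zeros of $g$ in $\D_j$. This number is therefore $O(\epsilon^{1/2}A)$.

Let $\mc Y_M$ be the set of the $y$ such that $v(y-\zeta)>\epsilon^{-1/4}$ for some zero $\zeta$ of $g_M$ with $v(\zeta)\geq r_\ast$. If $y\notin\mc Y_M$, then
\[
v(g(y))\leq v(g,\D_j)+\sum_{\zeta\in\D_j}v(y-\zeta)\leq A\mc E(y)+O(\epsilon^{1/4}A).
\]
The set $\mc Y_M$ is covered by at most $A+B=O(M^2)$ discs of radius $|\varpi|^{\epsilon^{-1/4}}$, and $\epsilon^{-1/4}$ exceeds a positive power of $M$. Hence the set of the points that lie in infinitely many $\mc Y_M$ has Hausdorff dimension $0$. At any other point, \eqref{eq: f} and Theorem~\ref{teo: weyl} (1) give $\NP_\kappa(M)\sim\theta(\eta)\Phi(M)$, where $\kappa=\kappa(\lambda_0,\eta)$. By convexity, $h_M(\kappa)\sim\theta(\eta)(M/\cc)^{1/D}$.
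\end{proof}
In cases (S) and (Q), with $L=K=F_{\mc P}$ and $\nu=(1,-1)$, the map $\nu$ identifies $T_0$ with $\mc O^\ast$. Every weight then has the form $\kappa(0,\eta)$. So, as $\omega$ varies, Theorem~\ref{teo: disc} covers the whole space of locally $F_{\mc P}$-analytic characters of $\mc O^\ast$.

We end by showing that the Weyl law does not hold at every weight.
\begin{prop}\label{prop: exceptional}
Suppose that $n=2$ and that $\mc S$ consists of one prime. For all $s$ in a dense $G_\delta$ subset of $\mc Z$, the ratio $\mc N_{\kappa(s,1)}(h)/h^D$ has no limit.
\end{prop}
\begin{proof}
Let $\lambda\in\mathbf X$ be dominant, with $\lambda_{|\Delta}=\omega$, and suppose that all the $\lambda_{1\sigma}-\lambda_{2\sigma}$ lie in $[k,2k]$. By (P1), the dimensions of $\Hom_{\Iw}(V_\lambda,\Pi)$ and of $\Hom_{\GL_2(\mc O_L)}(V_\lambda,\Pi)$ are inner products of the Brauer character of $V_\lambda$ with fixed projective characters. The Brauer character of $V_\lambda$ is $O(1)$ outside the center. So these dimensions are $w\dim V_\lambda+O(1)$ and $\frac w{q^d+1}\dim V_\lambda+O(1)$, respectively.

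By (P2), the local representations that contribute are irreducible unramified principal series or unramified twists of the Steinberg representation. The latter thus contribute $\frac{q^d-1}{q^d+1}\,w\dim V_\lambda+O(1)\gg k^D$ to the first space. On the Iwahori fixed vector of the twist by $\psi\circ\det$, the operator $U$ acts by $\lambda(t)\psi(\det t)$. The center acts on $\Pi$ by isometries, so $2v(\psi(\varpi))=-\sum_\sigma(\lambda_{1\sigma}+\lambda_{2\sigma})$. All these forms have therefore the same slope
\[
h=\frac{a_1-a_2}2\sum_\sigma(\lambda_{1\sigma}-\lambda_{2\sigma})\asymp k.
\]
They embed in the overconvergent forms of weight $\kappa(\lambda,1)$, so $h$ occurs there with multiplicity at least $\varepsilon h^D$, for a fixed $\varepsilon>0$.

The weights $\lambda$ as above, with $k$ larger than any given bound, are dense in $\mc Z$. The multiplicity of a given slope is a locally constant function of $s$, because the $P_i$ are continuous and Proposition~\ref{prop: hodge} is uniform in $s$. By Baire's theorem, for $s$ in a dense $G_\delta$ there are arbitrarily large $h$ at which $\mc N_{\kappa(s,1)}$ jumps by at least $\varepsilon h^D$. Since $\mc N_{\kappa(s,1)}(h)=O(h^D)$ by Proposition~\ref{prop: hodge}, the ratio has no limit.
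\end{proof}

\end{document}
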